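# A strictly stable minimal cone over a seven-sphere in $\mathbb R^9$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an embedded, non-equatorial minimal hypersphere in $\mathbb S^8$ whose cone is strictly stable. Stable minimal hypercones with an isolated singularity therefore need not be quadratic in $\mathbb R^9$, one dimension above the first in which they exist.

## 1. Introduction

Singularities of stable minimal hypersurfaces are modeled on stable minimal cones [SS81]. By Simons [Sim68], such a cone with an isolated singularity can only exist in $\mathbb R^n$ for $n\ge 8$, where the quadratic cones $C_{p,q}=C(\mathbb S^p\times\mathbb S^q)$ provide examples. It is a long-standing problem whether the lowest dimensions contain any others; see [Yau82, Problem 104] and [CMSW25] for the area-minimizing version in $\mathbb R^8$.

Among isoparametric cones, the first stable non-quadratic example is Cartan's cubic in $\mathbb R^{14}$; see [Law72, Law91]. Cui [Cui26a] recently proved that a cubic cone in $\mathbb R^{13}$, with singular link, is area-minimizing. Hsiang [Hsi83] constructed non-equatorial minimal hyperspheres, and Hsiang–Sterling [HS86] found such spheres with stable cones in high dimensions. Further minimal hyperspheres and high-dimensional minimizing cones appear in [X26, Cui26b, Zha26]. To our knowledge, no non-quadratic stable cone with a smooth embedded link was known below $\mathbb R^{14}$. Our theorem lowers this dimension to nine, which leaves only $\mathbb R^8$ undecided.

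**Theorem 1.** *There is a smooth, embedded, $O(2)\times O(6)$-invariant minimal hypersurface $\Sigma\subset\mathbb S^8$, diffeomorphic to $\mathbb S^7$ and not totally geodesic, such that*
$$\lambda_1\big(-\Delta_\Sigma-|\mathrm{II}_\Sigma|^2\big)>-9 .$$
*Equivalently, the non-quadratic cone $C(\Sigma)\subset\mathbb R^9$ is strictly stable.*

The hypersurface $\Sigma$ is obtained by shooting. It desingularizes the link of $C_{1,5}\times\mathbb R$ on opposite sides at the two poles. We control the profile near one pole by explicit barriers, a technique used for the Hardt–Simon leaves of quadratic cones in [Dav04, Szé20, FTW25]. Between the poles we compare it with the two invariant Jacobi fields of degree one on the cylinder. The main new ingredient is Proposition 2, which bounds the Riccati equation of the Jacobi operator after subtracting a conservation law from it. This removes the sensitive dependence on the curvature of the profile, so that coarse bounds suffice. We do not determine whether $C(\Sigma)$ is area-minimizing.

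## 2. Main Result

We write the points of $\mathbb R^9$ as $(\mathbf x,\mathbf y,z)\in\mathbb R^2\times\mathbb R^6\times\mathbb R$, set $v=|\mathbf y|$ and $t=\sqrt{5/6}\,z/v$, and consider cones
$$5|\mathbf x|^2=(1-e(t))\,v^2 .$$
The cylinder $C_{1,5}\times\mathbb R$ is $e\equiv0$. A prime denotes $d/dt$ and a dot denotes $t\,d/dt$. Decimal bounds are rounded in the safe direction. We use the notation
$$s=1-e,\quad y=\tfrac12\dot e,\quad w=y-e,\quad \omega=w-e,\quad g=\omega/s,\quad q=\tfrac5{24}e'^2,$$
$$K=5s+(1+w)^2+q,\quad \Lambda=1+t^2,\quad x=1/\Lambda,\quad \Delta=6\Lambda-e,\quad \mu=(6+w)^2/\Delta .$$
The area of $\{5|\mathbf x|^2=\Psi(v,z)\}$ is a constant multiple of
$$\int v^5\sqrt{20\Psi+|D\Psi|^2}\,dv\,dz. \tag{2.1}$$
For $\Psi=sv^2$ the square root is $2v\sqrt K$, and the Euler–Lagrange equation becomes
$$s\,e''+\tfrac12e'^2=12wK/\Delta. \tag{2.2}$$
Together with $\dot e=4e+2\omega$, this is equivalent to each of
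$$\dot w=1+(6-\mu)w-\frac{(1+w)^2(1-w)}s,\qquad \dot\omega=(C_0-\mu)\omega-e(e+\mu),\qquad s\dot g=C_1g-e^2-\mu w, \tag{2.3}$$
where
$$sC_0=3-2e+3e^2+(1+3e)\omega+\omega^2,\qquad C_1=3+2e+3e^2+3(1+e)\omega+\omega^2 .$$

With $s$ as the independent variable, the system for $(t,g)$ is of Briot–Bouquet type at $s=0$, with exponent $-2$ in the $g$-direction. For each $\tau>0$ it has a unique analytic solution with
$$t=\tau,\qquad g=\tfrac18\Big(1+\frac{49}{6\tau^2+5}\Big)\qquad\text{at } s=0,$$
and this solution depends continuously on $\tau$. Since $s=5|\mathbf x|^2/v^2$, the cone is smooth across $\{\mathbf x=0\}$. We follow the solution toward **decreasing** $t$, for $\tau^2\in[6.5,14]$. We set $a=0.19$ if $\tau^2<10.5$ (Case I) and $a=0.135$ otherwise (Case II).

**Lemma 1.** *The function $e$ decreases from $1$ to $\frac14$ on an interval $[t_1,\tau]$, where*
$$g_-:=0.19-0.075s-0.05s^2\le g\le a+0.09e=:g_+ .$$
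*Moreover, $0.7203\le t_1/\tau\le0.7401$ and $0.0792\le\omega(t_1)\le\frac34(a+0.0225)$. Below $t_1$, we have $\omega\ge0.3e$ up to the first zero of $e$. Up to the second zero, we have $\omega\le a$ as long as $t^2\ge\frac32$.*

*Proof.* Both inequalities are strict at $s=0$. While they hold, $2-1.9s\le y\le2-1.72s$. Integrating $d\log t/de=1/(2y)$ gives
$$(1-0.95s)^{1/1.9}\le t^2/\tau^2\le(1-0.86s)^{1/1.72}\le1-\tfrac12s-0.09s^2, \tag{2.4}$$
and hence the bounds on $t_1$. Also $t^2\ge\tau^2\sqrt e$ while $\omega\ge0$.

For a barrier $g(e)$, put $L=C_1g-e^2-2ys\,\frac{dg}{de}$. By (2.3), a first contact is impossible if $L>\mu w$ along $g_+$ and $L<\mu w$ along $g_-$.

Along $g_+$, dropping $\omega^2$ from $C_1$ gives
$$L\ge0.644+0.444e+0.15e^3\ \ \text{(I)},\qquad L\ge0.435+0.285e-0.078e^2+0.156e^3\ \ \text{(II)}.$$
On $[\frac14,1]$ we use $\sqrt e\ge\frac13(1+2e)$ and $(6+w)^2\le36+13w$, and obtain:

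| | $L\ge$ | $w\le$ | $\Delta\ge$ | $L\Delta-w(6+w)^2\ge$ |
|---|---|---|---|---|
| I | $0.58+0.6e$ | $0.2125+0.81e$ | $19+25e$ | $2.78-7.74e+6.47e^2$ |
| II | $0.385+0.37e$ | $0.1575+0.865e$ | $27+41e$ | $4.4-8.91e+5.44e^2$ |

Both quadratics have negative discriminant. On $[0,\frac14]$, the quotient $w(6+w)^2/L$ is at most $12.2+50e$ in Case I and $12.7+82e$ in Case II. If $t^2\ge\frac32$, this is less than $6-e+\max(9,6\tau^2\sqrt e)\le\Delta$.

Along $g_-$, we have $C_1\le8-6.86s+2.05s^2$, so for $s\le\frac34$,
$$L\le0.52-0.2034s-0.611s^2+0.5693s^3-0.1025s^4<0.55-0.42s.$$
Also $w\ge1-0.9s$, $(6+w)^2\ge35+14w$ and $\Delta\le89-41s-7s^2$. Therefore
$$w(6+w)^2-(0.55-0.42s)\Delta\ge0.05+3.23s-2.03s^2-2.94s^3>0 .$$

If $\omega=0.3e$ and $0<e\le\frac14$, then $\dot\omega-0.3\dot e=e(0.3C_0-1.3\mu-e-1.38)<0$, since $C_0<4$. So $\omega\ge0.3e$ persists.

Finally, $e$ decreases only where $2e+\omega>0$, so $e\ge-a/2$ while $\omega\le a$. At a point with $\omega=a$, $e\le0$ and $t^2\ge\frac32$, we have $C_0>2.9>\mu>|e|$. Then $\dot\omega>0$, so $\omega\le a$ persists. $\square$

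The linearization of (2.2) at $e=0$ is $\Lambda e''=12w$, with solutions $R=t^4-6t^2+1$ and $I=t^3-t$. We define functions $A,B,M,N$ by
$$e=AR+BI,\qquad e'=AR'+BI',\qquad M^2=A^2+B^2/16,\qquad N=\Lambda e''-12w .$$
Then
$$A'=\frac{NI}{\Lambda^4},\quad B'=-\frac{NR}{\Lambda^4},\quad w=\Lambda\big(A(t^2-1)+\tfrac12Bt\big),\quad \omega=A(6t^2-2)+\tfrac12B(3t-t^3). \tag{2.5}$$
The following table collects the constants used in Lemma 2 and Proposition 2.

| $\tau^2$ | $\bar M$ | $\bar\omega$ | $\Omega_0$ | $D$ | $\Omega_1$ | $\Omega_2$ | $\Phi_*$ |
|---|---|---|---|---|---|---|---|
| $[6.5,8)$ | 0.0317 | 0.205 | −0.12 | 2.90 | 0.43 | 0.59 | 5.5 |
| $[8,9.5)$ | 0.0212 | 0.19 | 0.34 | 2.61 | 0.81 | 1.04 | 4.8 |
| $[9.5,10.5)$ | 0.0156 | 0.19 | 0.615 | 2.80 | 1.11 | 1.42 | 5.7 |
| $[10.5,13)$ | 0.0121 | 0.135 | 1.055 | 2.27 | 1.29 | 1.52 | 5.3 |
| $[13,14]$ | 0.0078 | 0.135 | 1.263 | 2.16 | 1.46 | 1.75 | 5.7 |

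**Lemma 2.** *The solution exists on $[-1,t_1]$, and there $A>0$, $B>0$ and $M\le\bar M$. On $[1,t_1]$,*
$$0\le\omega\le\bar\omega,\qquad -\min(\omega,\tfrac12\bar\omega)\le e\le\min\big(\tfrac{10}3\omega,\ \tfrac14(t/t_1)^4\big), \tag{2.6}$$
*and $y\ge0$ if $t\ge\sqrt3$. At $t=-1$:*

1. *if $\tau^2=6.5$, then $B-2A>0.032$;*
2. *if $\tau^2=14$, then $A>0.233B$ and $B+4A<0.0381$.*

*Proof.* Equation (2.2) gives
$$\frac{\Delta}{6\Lambda}N=2w\omega-2e^2+2xew-\tfrac12e'^2+\tfrac1{12}(6\Lambda-1)g\,e'^2. \tag{2.7}$$
Write $t=\cot r$, $(A,B/4)=M(\sin\alpha,\cos\alpha)$ and $\psi=3r+\alpha$. Then
$$e=M\Lambda^2\sin(\psi+r),\qquad w=M\Lambda^2\sin(\psi-r),\qquad e'=4M\Lambda^{3/2}\sin\psi,$$
and $|\omega|\le2M\Lambda^{3/2}$. The right side of (2.7), divided by $M^2\Lambda^4$, therefore lies between the two numbers
$$2x(1-x)-h\pm\sqrt{h^2+16x(1-x)},\qquad h=1+3x-4g(1-x/6).$$

We argue by continuity, assuming $A,B\ge0$, $-0.15\le g\le0.22$ and $ex\le0.06$. Under these assumptions,
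$$-(3.4+6x)\le\frac N{M^2\Lambda^4}\le1.55. \tag{2.8}$$
In Case II we have $g\le0.1575$, and $1.55$ can be replaced by $1.42$.

*The amplitude.* A subscript $1$ denotes values at $t_1$. We have
$$\Lambda_1^3A_1=\tfrac14(t_1^2-3)+2\omega_1(t_1^2-1),\qquad t_1\Lambda_1^3B_1=3t_1^2-1-2\omega_1R_1, \tag{2.9}$$
$$\Lambda_1^4M_1^2=\tfrac1{16}+t_1^{-2}\big(\tfrac14+\tfrac12\Lambda_1\omega_1\big)^2 .$$
By Lemma 1, $\Lambda_1^2M_1$ is at most $0.415$ in Case I and $0.372$ in Case II.

By (2.5), $-M'=N\cos(\psi+r)/(4\Lambda^2)$. While $e\ge0$ and $t^2\ge2$, the cosine has the sign of $-(e+\Lambda\omega/2)\le0$. In this range (2.7) is at least
$$2y^2(1-t^{-2})-6ye+2e^2\ge-\frac{5t^2+4}{2(t^2-1)}\,e^2 ,$$
so $N\ge-3.16\,\Lambda^2t^{-4}e^2$. Since $e\le\frac14(t/t_1)^4$, the amplitude $M$ grows here by at most $0.0099\,t_1^{-3}\le0.035\Lambda_1^{-2}$.

From $\dot e\le4e+2a$, this range extends at least down to $t_*=\max\big(\sqrt2,\ t_1(1+\frac1{2a})^{-1/4}\big)$. Below $t_*$, (2.8) gives
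$$\frac1{M(t)}\ge\frac{\Lambda_1^2}{\Lambda_1^2M_1+0.035}-\Big[2.35\,\varsigma+\tfrac{16}{15}\varsigma^3+0.17\,\varsigma^5\Big]_{\varsigma=t}^{\varsigma=t_*}. \tag{2.10}$$
This yields the values of $\bar M$. It also shows that $\Lambda_1^2M\le0.61$ everywhere and $\Lambda_1^2M\le0.494$ for $t\ge1$.

*Positivity.* By (2.5) and (2.8), $\Lambda_1^4A$ drops by at most $0.097(t_1^2-1)^2+1.02$. Its initial value is at least $\Lambda_1(0.408t_1^2-0.909)$, which is larger because $t_1^2\ge3.37$. Likewise, $\Lambda_1^4B$ starts above $21$ and drops by less than $11$.

So $A,B>0$. Lemma 1, the bound $|\omega|\le2M\Lambda^{3/2}$ for $t^2\le\frac32$, and the bound $\omega\ge-4M$ on $[-1,1]$ now close the continuity argument. They also give (2.6), since $w\ge0$ for $t\ge1$. For $t\ge\sqrt3$ we have $0<\psi<\pi$, so $y>0$.

*The endpoint $\tau^2=6.5$.* Here $t_1\le1.887$, and (2.9) gives $B_1-2A_1\ge0.0475$. On $[-1,t_1]$, the negative and positive parts of $R+2I$ have integrals at most $5.03$ and $0.74$. Hence $B-2A$ drops by at most
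$$(1.55\cdot5.03+9.4\cdot0.74)\bar M^2<0.015 .$$

*The endpoint $\tau^2=14$.* Here $2.695\le t_1\le2.77$, and (2.10) gives $M<0.00673$. So $B+4A\le\sqrt{32}\,M<0.0381$.

Suppose first that $(t_1,\omega_1)=(2.695,0.0792)$. Then $\Lambda_1^4(A_1-0.233B_1)>3.3$. By (2.10), $\Lambda_1^2M\le0.38$ for $t\ge1.468$, and $\Lambda_1^2M\le0.406$ everywhere. The polynomial $I+0.233R$ changes sign near $1.468$, $0.19$ and $-0.681$. Its two positive parts have integrals at most $8.42$ and $0.22$, and its negative parts total at most $0.89$. The drop of $\Lambda_1^4(A-0.233B)$ is therefore at most
$$1.42\cdot8.42\cdot0.38^2+(1.42\cdot0.22+9.4\cdot0.89)\cdot0.406^2<3.2 .$$
As $t_1$ or $\omega_1$ increases, the initial value grows at rates above $19$ and $100$, respectively. The bound for the drop grows at rates below $7$ and $50$. This proves (2). $\square$

We can now select a solution that closes up at the second pole.

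**Proposition 1.** *For some $\tau^2\in(6.5,14)$, the solution exists for all $t\le\tau$ and satisfies*
$$e<0,\qquad -\tfrac16<w<0,\qquad 0<-y\le0.35\,t^2\qquad\text{for } t\le-1 .$$
*The closure of the corresponding cone has a smooth embedded link diffeomorphic to $\mathbb S^7$.*

*Proof.* For $t\le-1$, the dot is the derivative in $\log|t|$. Set
$$\varepsilon=-e,\quad\eta=-w,\quad Y=\varepsilon+\eta,\quad\theta=\dot\eta,\quad k=\frac Y{t^2},\quad u=\frac Ys,\quad\xi=\frac{6-\eta}\Delta,\quad\beta=1-u-\xi .$$
At $t=-1$ we have $\varepsilon=4A>0$ and $\eta=B\in(0,\frac16)$. From (2.3),
$$\theta=(6-\mu-\eta)\eta-(1-\eta^2)u,\qquad \dot\varepsilon=2Y,\qquad\dot k=\theta/t^2,$$
$$\dot u=2u(1-u)+\theta/s,\qquad\dot\xi=-2\xi(1-\xi)-\theta/\Delta,$$
$$\dot\theta=(5-4\xi+u-3\eta\beta)\theta-2(1-\eta^2)u\beta. \tag{2.11}$$

While $\theta\ge0$ and $\eta\le\frac16$, the solution persists and $k\le\sqrt{32}\,\bar M+\frac16<0.35$. This implies $\beta>0$, so $\dot\theta<0$ at a zero of $\theta$. The equalities $\theta=0$ and $\eta=\frac16$ cannot hold together, since they would force $\beta=0$.

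Let $\mathcal A$ be the set of $\tau$ for which $\theta$ becomes negative before $\eta$ reaches $\frac16$. Let $\mathcal B$ be the set for which $\eta$ exceeds $\frac16$ while $\theta$ has stayed positive. These sets are open and disjoint.

*The value $\tau^2=6.5$ lies in $\mathcal B$.* At $t=-1$, Lemma 2 gives
$$\theta\ge2\eta-\varepsilon>0.064>0.1-0.08\xi .$$
Suppose that $\theta=0.1-0.08\xi$ at a later point. Minimizing (2.11) over $u$ gives
$$\dot\theta\ge(4.5-3.5\xi)\theta-\tfrac18(2-2\xi-1.5\theta)^2\ge0.022+0.159\xi-0.162\xi^2 .$$
This exceeds $-0.08\dot\xi=0.16\xi(1-\xi)+0.08\theta/\Delta$, which is impossible at a first contact. So $\theta>0.06$ until $\eta$ reaches $\frac16$.

*The value $\tau^2=14$ lies in $\mathcal A$.* Put $\gamma=x(1.45-0.55x)$. We claim that $\theta<\gamma u$ while $\theta\ge0$ and $\eta\le\frac16$.

At $t=-1$ we have $\varepsilon>0.932\eta$ and $\eta<0.0198$, so
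$$\theta\le(3+\varepsilon/4)\eta-(1-\eta^2)u<0.5875u=\gamma u .$$
While the claim holds, $\dot k\le\gamma k$. Since $\dot x=-2x(1-x)$, this integrates to
$$Y\le0.0381(1.6-1.2x)(1-x)/x. \tag{2.12}$$
At a first contact, (2.11) and $1/s\ge1-u$ give
$$\frac{(\theta-\gamma u)^{\textstyle\cdot}}u\le(2+3\gamma+\gamma^2)u-H(x)+(4\gamma-2)(x-\xi)+\eta\beta(2\eta-3\gamma),$$
$$H=2-9.25x+14.6525x^2-5.995x^3+0.3025x^4 .$$

- For $0.15\le x\le\frac12$, the last two terms total at most $0.002$. Using $u\le Y$ and (2.12), the first two total less than $-0.005$. The worst point is near $x=0.34$, where they are $0.306$ and $-0.317$.
- For $x\le0.15$, the last two terms total at most $(1-u)/18$, and (2.12) gives $1-u\ge x/(0.074+0.93x)$. The right side is then negative because $1.94+4.3x>(13.6-13.5x)(0.074+0.93x)$.

This proves the claim. Integrating it with $u\le k_0t^2/(1+k_0t^2)$, where $k_0=0.0732$, gives $\eta\le0.0198+0.115<\frac16$. If $\theta$ stayed non-negative, then $u\to1$ and $\mu\to0$, so $\lim\theta=6\lim\eta-1<0$. This contradiction shows that $\tau^2=14$ lies in $\mathcal A$.

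By connectedness, some $\tau$ lies in neither set. For this $\tau$ we have $\theta>0$ and $\eta<\frac16$ on $(-\infty,-1]$, and $k$ increases to a positive limit. The function $U=|\mathbf x|$ of $(\mathbf y,z)$ satisfies
$$5U^2=(1-\eta)v^2+\tfrac56kz^2,\qquad U_v=\frac{(1-\eta)v}{5U},\qquad U_z=\frac{kz}{6U}.$$
So $U$ extends as a positive $C^1$ function across $\{v=0,\ z<0\}$. It is a weak solution of
$$\operatorname{div}\frac{DU}{\sqrt{1+|DU|^2}}=\frac1{U\sqrt{1+|DU|^2}},$$
and is therefore smooth.

The profile is a graph over $t$, so the link is embedded. It consists of $D^2\times\mathbb S^5$ and $\mathbb S^1\times D^6$, glued equivariantly along a principal orbit. This is $\mathbb S^7$. $\square$

We turn to the Jacobi operator. Put
$$\rho=\sqrt{6/K},\qquad m=3-2w,\qquad\Gamma=t(1+w)+\tfrac5{12}e',$$
$$p=\tfrac56\rho^3s\Delta,\qquad b=12\rho t+\rho^3m\Gamma,\qquad c=24\rho-\rho^3m^2 .$$

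**Lemma 3.** *The Jacobi operator of the cone, applied to $v^{-3}K^{-1/2}f(t)$, is a positive multiple of $(pf')'+(b'-c)f$. Moreover, $(\rho\Gamma)'=\rho(1+6w)$ and $b'-c=\rho^3V$, where*
$$\begin{aligned}\tfrac1{10}\Delta V={}&6t^2(m_1m_2-y)+y\big[(6-5g)m_2+(2+3e)m_1+y+e-6\big]\\&-w\big(5s+(1+w)^2\big)+\tfrac15q(6-5g)(3+2e),\end{aligned} \tag{2.13}$$
*with $m_1=e-gy=(e-w^2)/s$ and $m_2=4-3e+w$.*

*Proof.* The variation $\delta\Psi=v^{-2}f$ has normal speed $\frac12v^{-3}K^{-1/2}f$. The second variation of (2.1) is a constant multiple of the integral, against $dt\,dv/v$, of
$$\rho^3\Big(K\big[(2f+tf')^2+\tfrac56f'^2\big]-(mf-\Gamma f')^2\Big)=pf'^2+2bff'+cf^2 .$$
This gives the first assertion. The identity for $\rho\Gamma$ is (2.2) in divergence form. Equation (2.2) also gives
$$\frac{K'}K=\frac{12w\Gamma/\Delta-e'}s=-\frac{12tm_1+(6-5g)e'}\Delta. \tag{2.14}$$
Substituting (2.2) and (2.14) into $b'-c$ yields (2.13). $\square$

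Let $f$ be the solution of $(pf')'+\rho^3Vf=0$ that is regular at $\tau$, with $f(\tau)=1$. While $f>0$, the flux $\Phi=pf'/f$ satisfies
$$-\Phi'=\Phi^2/p+\rho^3V,\qquad\Phi(\tau)=0 .$$
An upper bound for $\Phi$ prevents $f$ from vanishing.

**Proposition 2.** *For every $\tau^2\in[6.5,14]$, we have $f>0$ on $[-1,\tau]$, and $\Phi<6\rho^3s$ at $t=-1$.*

*Proof.* Set
$$G=1.2\rho\Gamma+t(13.8+0.75e),\qquad j=b-G,\qquad E=c-G',\qquad\Omega=\Phi+j .$$
Then
$$-\Omega'=\frac{(\Omega-j)^2}p-E. \tag{2.15}$$
By Lemma 3, the coefficients no longer involve $e''$:
$$E=\rho(22.8-7.2w)-\rho^3m^2-13.8-3.75w+2.25\omega,$$
$$j=tJ+\tfrac5{12}\rho(\rho^2m-1.2)e',\qquad J=12\rho+\rho(\rho^2m-1.2)(1+w)-13.8-0.75e .$$
With $\kappa=5/(6\tau^2)$, the initial value is
$$\Omega(\tau)=\tau\Big(15\sqrt{1.5}\,(1+\kappa)^{-1/2}-1.2\sqrt6\,(1+\kappa)^{1/2}-14.55\Big).$$
It increases with $\tau$. In the five rows of the table it is at most $-0.439$, $0$, $0.257$, $0.82$ and $1.019$. We bound $\Omega$ from above by comparison, in three steps.

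*Step 1: the interval $[t_1,\tau]$.* Let $\vartheta=t/\tau$, so that $e\le\vartheta^4\le w$ by (2.4). Lemma 1 gives $5y^2/84\le q\le10e/(3\tau^2)$. We claim that $\rho\le0.97+0.225w$ and
$$\rho\ge\max(1.01,\ 0.895+\tfrac w4)\ \ \text{(I)},\qquad\rho\ge\max(1.025,\ 0.925+\tfrac w4)\ \ \text{(II)}. \tag{2.16}$$
Indeed, $K$ times the square of each bound is increasing in $g$ and $q$. It is therefore enough to insert $g_\pm$ and the extreme values of $q$. The resulting polynomials in $e\in[\frac14,1]$ are at least $6.03$ for the upper bound and at most $5.99$ for the lower bounds.

The quantity $E$ increases with $\rho$ in this range. At $\rho=0.925+w/4$,
$$E\ge0.163-0.983w+1.172w^2-0.627w^3-0.507w^4-0.063w^5+2.25\omega\ge0.07-0.93e^3 .$$
The last inequality holds for $g_-\le g\le g_+$. Its margin is smallest along $g_-$ near $e=0.7$, where it is about $0.005$. In Case I we also use $\partial_\rho E\le3+9w$. Hence
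$$-E\le0.93\vartheta^{12}+0.22\vartheta^4+0.08\ \ \text{(I)},\qquad-E\le0.93\vartheta^{12}-0.07\ \ \text{(II)}. \tag{2.17}$$

Suppose first that $\vartheta\ge0.93$, so that $e\ge0.74$. In (2.13),
$$m_1m_2-y=s(2e-\omega)-gym_2\in[-4(a+0.09),\,0],$$
and the terms after $6t^2(m_1m_2-y)$ have a sum between $0$ and $28$. Thus $|V|\le38(a+0.09)$. Also $\rho^3\le1.707$ and $p\ge21.5\,\tau(\tau-t)$. The equation for $\Phi$ then gives $|\Phi|\le19(\tau-t)$ in Case I and $|\Phi|\le15(\tau-t)$ in Case II.

By (2.15) and (2.17), $\Omega$ grows on this interval by at most $0.11\tau$ in Case I and $0.065\tau$ in Case II. So $\Omega(0.93\tau)\le\Omega_0$.

Now suppose that $\vartheta\le0.93$. The function $j$ increases with $\rho$, and the bounds on $\rho$ give
$$j\le0.89t+1.12/t,\qquad j\ge-0.61t+0.5/t\ \ \text{(I)},\qquad j\ge-0.15t\ \ \text{(II)}.$$
The extreme values of $J$ occur near $w=0.66$, $0.46$ and $0.4$, respectively. From (2.16) and $p\ge5\rho^3(1-\vartheta^4)(t^2+\frac56)$ we get $\int dt/p\le0.11/\tau$. The right sides of (2.17) integrate to at most $0.066\tau$ and $0.014\tau$.

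Start a comparison function at $\Omega_0$, and let it grow at the rate $D^2/p$ plus the right side of (2.17). It stays within $D$ of $j$, so it is a supersolution of (2.15). This gives $\Omega(t_1)\le\Omega_1$.

*Step 2: the interval $[1,t_1]$.* Write $\rho=1+\sigma$ and $\sigma_0=(5e-2w-w^2-q)/12$. On $[-1,t_1]$ we have $|\sigma_0|\le0.07$, so $\sigma_0\le\sigma\le\sigma_0+1.7\sigma_0^2$. The following identities are exact:
$$\begin{aligned}J&=-0.2w-2w^2-0.75e+\sigma(19.8+1.8w-6w^2)+m(1+w)\sigma^2(3+\sigma),\\E&=4\omega+0.35q-3.65w^2+w\sigma(28.8-12w)-\sigma^2\big[m^2(3+\sigma)+2.1(3+2\sigma)\rho^{-2}\big].\end{aligned} \tag{2.18}$$
Let $e_+=\max(e,0)$ and $y_-=\max(-y,0)$. Inserting the bounds for $\sigma$, and using Lemma 1 and (2.6), we obtain on $[1,t_1]$
$$p\ge5\Lambda(1-0.56\omega-0.6e_+),\qquad E\ge4\omega-9.5\omega^2-6e_+\omega,$$
$$-t\big(3.55\omega-4e+0.05|e|+3.65w^2+1.6y_-\big)\le j\le t(4e-2\omega)_++0.41 .$$

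Consider the resulting upper bound for
$$\delta=\frac{(\Omega-j)^2}p-E-\frac{\Omega^2}{5\Lambda},\qquad\Omega_1\le\Omega\le\Omega_2 .$$
It is convex in $\omega$, and convex along the edges of the polygon (2.6) on each side of $e=0$. So it suffices to evaluate it at the vertices
$$(e,\omega)=(0,0),\ (0,\bar\omega),\ (\tfrac14,0.075),\ (\tfrac14,\bar\omega),\ (-\tfrac12\bar\omega,\bar\omega),\ (-\tfrac12\bar\omega,\tfrac12\bar\omega).$$
The last vertex is not needed for $t\ge\sqrt3$, where $y\ge0$.

- In Case I, this gives $\delta\le0.12$. The largest values occur at the fourth and fifth vertices, in the third row of the table.
- In Case II, it gives $\delta\le0$ for $t\ge\sqrt3$ and $\delta\le0.06$ otherwise. The largest value occurs at the last vertex.

These majorants have integrals $\bar\delta\le0.12(t_1-1)$ and $\bar\delta\le0.05$. By comparison,
$$\Omega(1)\le\Big(\frac1{\Omega_1+\bar\delta}-\frac{\arctan t_1-\pi/4}5\Big)^{-1}\le\Omega_2 .$$

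*Step 3: the interval $[-1,1]$.* Here $|e|,|w|\le4\bar M$ and $|e'|\le11.4\bar M$. With $p_0=5(1-3\bar M)$, the expansions in Step 2 give $p\ge p_0\Lambda$, $E\ge4\omega-12\omega^2$, and
$$\big|j-A(4t^5-42t^3+2t)-B(5.75t^4-7t^2-0.75)\big|\le250\bar M^2 .$$
Hence $|j|\le37\bar M+250\bar M^2$. Since $A,B>0$, we also have $j\ge-13\bar M-250\bar M^2$ for $t\le0.6$.

By (2.5), $E\ge0$ on $[0.6,1]$. On the whole interval,
$$-\omega\le\bar M\big((2-6t^2)_+^2+4(t^3-3t)_+^2\big)^{1/2},$$
so the negative part of $E$ has integral at most $15\bar M+125\bar M^2$.

The function $\arctan t$ changes by less than $0.245$ on $[0.6,1]$ and by less than $1.326$ on $[-1,0.6]$. Define
$$P_1=\Omega_2+37\bar M+250\bar M^2,\qquad P_2=\Big(\frac1{P_1}-\frac{0.245}{p_0}\Big)^{-1}-9\bar M+125\bar M^2 .$$
Comparison on the two subintervals gives
$$\Phi(-1)\le\Big(\frac1{P_2}-\frac{1.326}{p_0}\Big)^{-1}\le\Phi_* .$$
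Finally, $K\le6s$ at $t=-1$. Therefore $6\rho^3s\ge6(1+4\bar M)^{-1/2}$, which exceeds $\Phi_*$ in every row. $\square$

**Remark 1.** The cone $C_{1,5}$ is stable but not area-minimizing, by Simões [Sim74]. Its behavior is reflected in the first term of (2.15): the initial value $\Omega(\tau)$ grows linearly in $\tau$. The upper bound $\tau^2<14$ in Proposition 1 is thus essential to our argument.

*Proof of Theorem 1.* Let $\Sigma$ be the link from Proposition 1. It is not totally geodesic, since the only invariant equator is $\{z=0\}$. Its cone is not quadratic, since $\Sigma$ is a sphere.

We first show that
$$\widehat\Phi=\rho^3s\,\big(5|t|+|t|^{-1}\big)$$
is a supersolution of the equation for $\Phi$ on $t\le-1$. In the notation of Proposition 1, $t\Gamma=t^2(1-\eta)-\frac56Y\ge0$. By (2.14),
$$\begin{aligned}S&:=\rho^{-3}\big(\widehat\Phi'+\widehat\Phi^2/p\big)+V\\&=(5+t^{-2})\Big(Y-\frac{18\eta t\Gamma}\Delta\Big)+s\Big(t^{-2}-5+\frac{6(5|t|+|t|^{-1})^2}{5\Delta}\Big)+V .\end{aligned}$$
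The middle term is at most $-0.8sx$, and $Y/t^2\le2x\varepsilon+x/3$. So
$$S\le5Y-90\eta t\Gamma/\Delta+V+1.2x\varepsilon .$$

In (2.13) we now have $m_1=-(\varepsilon+\eta^2)/s$, $m_2\ge3s$, and $6-5g=(6+\varepsilon+5\eta)/s\le7$. These give
$$\tfrac1{10}\Delta V\le6t^2(\eta-2\varepsilon-3\eta^2)-Y(11.6+\varepsilon+14\eta)+\eta(6+5\varepsilon)+3.5kY .$$
Since $k\le0.35$ and $\Delta\le13t^2$, it follows that
$$S\le\frac{10}\Delta\big(-9t^2\varepsilon+(3.5k-2.6)Y\big)+1.2x\varepsilon<0 .$$
By Proposition 2, we conclude that $f>0$ on $(-\infty,\tau]$ and $\Phi\le\widehat\Phi$ on $(-\infty,-1]$.

Suppose that $\lambda_1\le-9$. The positive first eigenfunction is invariant. Extend it to the cone with homogeneity $-3$, and write the extension as $v^{-3}K^{-1/2}f_1(t)$. On functions of this degree, the Jacobi operator acts as $\Delta_\Sigma+|\mathrm{II}_\Sigma|^2-9$. So Lemma 3 gives
$$(pf_1')'+\rho^3Vf_1\ge0 .$$
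The Wronskian $p(f_1'f-f_1f')$ is therefore non-decreasing, and it vanishes at $\tau$. Consequently,
$$pf_1'/f_1\le\Phi\le\widehat\Phi\qquad\text{for }t\le-1 .$$
Since $p\ge5\rho^3st^2$, this implies $\limsup_{t\to-\infty}|t|f_1'/f_1\le1$.

On the other hand, the eigenfunction is smooth and positive along $\Sigma\cap\{v=0\}$. Near this orbit, $v\sqrt K$ and $v|t|$ are smooth and positive as well. Hence $f_1$ is $t^{-2}$ times a smooth positive function on $\Sigma$, and $|t|f_1'/f_1\to2$. This contradiction proves that $\lambda_1>-9$. $\square$
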